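\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\vp}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Invisible objects for the light ray transform on smooth spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we ask whether a compactly supported, time-dependent object is determined by its integrals over all light rays. This is true in Minkowski space, and also for analytic and stationary spacetimes under geometric assumptions. We show that it is false for smooth spacetimes. In every dimension $1+n\geq 3$, there are smooth Lorentzian metrics, arbitrarily close to the Minkowski metric and equal to it outside an arbitrarily small set, for which the unweighted light ray transform has an infinite dimensional kernel. The same holds for tensors of every order, modulo the natural kernel. Moreover, any smooth compactly supported data set is the transform of an object in such a spacetime. The proof uses the microlocal distinction between visible and invisible directions. We let both the object and the medium oscillate in invisible directions, and we show that their interaction can produce arbitrary data.
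\end{abstract}

\section{Introduction}\label{sect:intro}

When an object changes while a signal is passing through it, the measured data are integrals along curves in spacetime. For signals that travel at the wave speed, these curves are the null geodesics of a Lorentzian metric, and the forward operator is called the light ray transform. It appears in the recovery of time-dependent coefficients of wave equations \cite{St89,SY,FIKO}, in the analysis of the cosmic microwave background \cite{LOSU18,VW}, and in the linearization of the Lorentzian scattering rigidity problem \cite{St24}. In each of these applications, one needs to know whether the transform is injective.

In Minkowski space, the data give the Fourier transform of the object on the cone of spacelike frequencies. A compactly supported object is then determined by analytic continuation \cite{St89}. Stefanov \cite{St17} proved support theorems for real analytic metrics that have a strictly convex timelike foliation; see also \cite{MST}. Injectivity for static and stationary metrics was obtained, under geometric assumptions, by Feizmohammadi, Ilmavirta, Kian and Oksanen \cite{FIKO,FIO}. For general smooth metrics, Lassas, Oksanen, Stefanov and Uhlmann \cite{LOSU20} showed that spacelike singularities can be recovered in the absence of conjugate points, whereas timelike singularities are lost.

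The loss of timelike singularities makes the inversion unstable, so injectivity cannot be carried over to nearby metrics by a perturbation argument. To our knowledge, it has remained open whether the light ray transform is injective for smooth metrics, even for small compactly supported perturbations of the Minkowski metric. The Lorentzian Calder\'on problem near the Minkowski geometry was solved in \cite{AFO} by a method that avoids this transform.

We answer the question in the negative. Our metrics have the simple form
\[
g_c=-\md t^2+c(t,x)^{-2}|\md x|^2 ,
\]
where the wave speed $c$ is smooth, $c-1$ is as small as we like in any given $C^m$ norm, and $c-1$ is supported in any given open set. For suitable $c$, the kernel on smooth compactly supported functions is infinite dimensional, and the same is true for tensors modulo the natural kernel (Theorem \ref{thm:kernel}). This follows from a stronger fact: no range condition holds for all such speeds, because every smooth compactly supported data set occurs for one of them (Theorem \ref{thm:range}).

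Our starting point is the analysis of dynamic tomography by Hahn and Quinto \cite{HQ}. They showed that a singularity of a moving object is detected only if it is conormal to one of the integration curves. The dynamics can therefore make a whole cone of directions invisible, and the forward operator smooths singularities in that cone. They also observed that a sharp cutoff in time adds singularities, while a smooth one does not. We use these principles constructively. An oscillation of the object in an invisible direction gives negligible data. An oscillation of the wave speed in an invisible direction has a negligible first order effect on the rays. However, the product of two such oscillations has a non-oscillating part, and this part is visible. By switching smoothly between many invisible directions, we can give it any desired shape.

Several other ideas in the proof have earlier sources. The closest non-uniqueness result is Boman's example of a non-injective Radon transform with a smooth positive weight \cite{Bo}. There, the weight is an arbitrary function of the point and the line, so it can be adjusted on each line separately. Here, there is no weight, and a single function $c(t,x)$ has to serve all rays through $(t,x)$. Correcting errors in successive thin layers is familiar from counterexamples to unique continuation \cite{AB}. Cancelling an error by the mean of a product of fast oscillations goes back to Nash \cite{Na54}; see \cite{DS}. Oscillations with disjoint supports in time are used in fluid dynamics in \cite{CL,GR}, and our iteration with smoothing is of Nash--Moser type \cite{Na56}.

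In Section \ref{sect:basis}, we describe the model and the invisible directions. In Section \ref{sect:interaction}, we compute the interaction of two invisible oscillations and state that the resulting weights span all functions of the direction. Section \ref{sect:step} uses this to cancel given data up to a much smaller error. The main theorems are stated and proved in Section \ref{sect:main}. Two more technical proofs are given in the appendix.

\section{Mathematical basis}\label{sect:basis}

Let $n\geq2$, and let the integer $\nu\geq0$ be the order of the tensors under consideration. The case of functions is $\nu=0$. Constants $C,C_m,\dots$ depend only on $n$, $\nu$ and the displayed indices, unless we say otherwise.

Points in the phase space $Z=\R^n\times(\R^n\setminus0)$ are denoted $z=(x,\xi)$, and we write $v=\xi/|\xi|$. All functions on $Z$ that we use are positively homogeneous in $\xi$, of degree $\nu-1$, $0$ or $1$. We define
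\[
\norm{u}_m=\max_{|\alpha|\leq m}\ \sup_{x\in\R^n,\ |\xi|=1}|\partial_z^\alpha u(x,\xi)| .
\]
By homogeneity, the supremum over $1/2\leq|\xi|\leq2$ gives an equivalent norm. We will use the standard interpolation inequality
\begin{equation}\label{interp}
\norm{u}_j\leq C_m\left(\theta^j\norm{u}_0+\theta^{j-m}\norm{u}_m\right),\qquad 0\leq j\leq m,\quad\theta\geq1 .
\end{equation}

\subsection{Mathematical model for a time-dependent medium}

Let $c=1+h$, where $h\in C_c^\infty(\R^{1+n})$ is real and $|h|\leq1/2$. The metric $g_c$ is globally hyperbolic, and each slice $\{t=\mathrm{const}\}$ is a Cauchy surface. Its geodesics are generated by the Hamiltonian $\frac12(c^2|\xi|^2-\xi_0^2)$, where $\xi_0$ is dual to $t$. On a future directed null geodesic with affine parameter $\sigma$, we have $\xi_0=-c|\xi|$, and therefore
\begin{equation}\label{rays}
\frac{\md t}{\md\sigma}=c|\xi|,\qquad \frac{\md x}{\md t}=c\,v,\qquad\frac{\md\xi}{\md t}=-|\xi|\nabla_xc .
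\end{equation}
Let $\gamma_z$ be the null geodesic that has position and momentum $z\in Z$ at time $t=0$. Up to orientation and a shift of the parameter, every null geodesic is of this form.

\begin{definition}
The \emph{light ray transform} of a smooth, compactly supported, symmetric covariant $\nu$-tensor $f$ is
\[
\cL_cf(z)=\int_\R f_{\gamma_z(\sigma)}\big(\dot\gamma_z(\sigma),\dots,\dot\gamma_z(\sigma)\big)\,\md\sigma .
\]
The \emph{natural kernel} consists of the tensors $\md^s\mathfrak a+g_c\odot\mathfrak b$, where $\mathfrak a$ and $\mathfrak b$ are smooth compactly supported symmetric tensors of orders $\nu-1$ and $\nu-2$. Here $\md^s$ is the symmetrized covariant derivative, $\odot$ is the symmetric product, and tensors of negative order are zero. In particular, the natural kernel is $\{0\}$ for functions.
\end{definition}

Note that $\cL_cf$ is homogeneous of degree $\nu-1$ in $\xi$. By \eqref{rays}, differentiation along the rays with respect to $t$ is the operator
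\begin{equation}\label{def:X}
X_h=X_0+B_h,\qquad X_0=\partial_t+v\cdot\nabla_x,\qquad B_h=h\,v\cdot\nabla_x-|\xi|\,\nabla_xh\cdot\nabla_\xi .
\end{equation}
It preserves homogeneity in $\xi$.

\begin{lemma}\label{lemma:transport}
Let $F\in C_c^\infty(\R^{1+n})$ be supported in $0\leq t\leq T$. Assume that $u(t,z)$ is smooth, that $X_hu=F|\xi|^{\nu-1}$, and that $u(T,\cdot)=0$. Then
\[
\cL_c\big(c^{1-\nu}F\,\md t^\nu\big)=-u(0,\cdot).
\]
\end{lemma}

\begin{proof}
By \eqref{rays}, the integrand is $c^{1-\nu}F\,(c|\xi|)^\nu\,\md\sigma=F|\xi|^{\nu-1}\md t$. This is the differential of $u$ along the ray.
\end{proof}

\subsection{Visible and invisible directions}

Following \cite{HQ}, we call a covector \emph{visible} if it is conormal to some integration curve, and \emph{invisible} otherwise. For $c=1$, consider the phase
\begin{equation}\label{phase}
\vp(t,x)=\lambda(\tau t-\omega\cdot x),\qquad\omega\in S^{n-1},\quad\tau,\lambda>0 .
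\end{equation}
Its derivative along the rays is
\[
X_0\vp=\lambda(\tau-s),\qquad s:=\omega\cdot v\in[-1,1].
\]
Thus, $\md\vp$ is invisible exactly when $\tau>1$, i.e., when it is timelike. In this case one can integrate by parts along every ray. So, if $a$ is a fixed smooth cutoff, the data of $a\cos\vp$ are $O(\lambda^{-\infty})$. They do not vanish exactly, and our task is to remove such remainders by changing the medium.

\section{The interaction of invisible oscillations}\label{sect:interaction}

For $\tau>1$ and $s\in[-1,1]$, define the weight
\begin{equation}\label{def:W}
W_\tau(s)=\frac{1-s^2}{(\tau-s)^2}+\frac{\nu s}{\tau-s}.
\end{equation}
Since $1-s^2\leq2(\tau-s)$, we have $|W_\tau|\leq(2+\nu)/(\tau-1)$. The following calculation is the basis of our construction.

\begin{example}\label{ex:interaction}
Let $\vp$ be given by \eqref{phase} with $\tau>1$. Let the object be $F=a\cos\vp$ with a constant $a$. Then $X_0U=F|\xi|^{\nu-1}$ is solved by
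\begin{equation}\label{def:U}
U=\frac{a\,|\xi|^{\nu-1}\sin\vp}{\lambda(\tau-s)} .
\end{equation}
Now let the medium oscillate with the same phase, $h=b(t,x)\cos\vp$. Then $\nabla_xh=\lambda b\,\omega\sin\vp+\nabla_xb\cos\vp$. On $|\xi|=1$, we have $\omega\cdot\nabla_\xi s=1-s^2$ and $\omega\cdot\nabla_\xi|\xi|=s$, so that
\begin{align*}
B_hU={}&-ab\,\frac{s}{\tau-s}\cos^2\vp-ab\left(\frac{(\nu-1)s}{\tau-s}+\frac{1-s^2}{(\tau-s)^2}\right)\sin^2\vp\\
&-\frac a\lambda\,\nabla_xb\cdot\nabla_\xi\Big(\frac{|\xi|^{\nu-1}}{\tau-s}\Big)\cos\vp\sin\vp .
\end{align*}
Consequently,
\begin{equation}\label{mean}
B_hU=-\frac{ab}2\,|\xi|^{\nu-1}W_\tau(\omega\cdot v)+a_2e^{2\mi\vp}+a_{-2}e^{-2\mi\vp},
\end{equation}
where $a_{\pm2}$ do not contain $\vp$. The last two terms oscillate in an invisible direction. The first term does not oscillate, and it depends on the direction $v$ of the ray.
\end{example}

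Our next result says that these weights approximate every function on the sphere. It is essential that the cost is only polynomial in the angular resolution $\theta$.

\begin{proposition}\label{prop:span}
There are an integer $K\geq1$ and a number $\theta_*$, depending only on $n$ and $\nu$, with the following property. For each $\theta\geq\theta_*$, there are an integer $J\leq\theta^K$ and, for $j=1,\dots,J$,
\[
\tau_j\in[1+\theta^{-2},\theta^K],\qquad\omega_j\in S^{n-1},
\]
and real linear functionals $\beta_j$ on $C(S^{n-1})$ of norm at most $\theta^K$, such that
\begin{equation}\label{span}
\sup_{v\in S^{n-1}}\Big|Y(v)-\sum_{j=1}^J\beta_j(Y)\,W_{\tau_j}(\omega_j\cdot v)\Big|\leq C_m\theta^{K-m}\norm{Y}_{C^m}
\end{equation}
for all $Y\in C^\infty(S^{n-1})$ and all $m\geq0$.
\end{proposition}

The proof is given in Appendix \ref{proof:span}.

\section{The correction step}\label{sect:step}

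In this section, we cancel a small data set $e$ in a thin time slab, up to an error that is much smaller than $e$. With $K$ as in Proposition \ref{prop:span}, let
\begin{equation}\label{parameters}
p=2K+5,\qquad\lambda=\theta^p,\qquad\Theta=\theta^{K+2},\qquad T=\theta^{-1/2}.
\end{equation}
We increase $\theta_*$ where necessary, but only in terms of $n$ and $\nu$.

\begin{proposition}\label{prop:step}
Let $\theta\geq\theta_*$. Let $e\in C^\infty(Z)$ be real, homogeneous of degree $\nu-1$, and supported in $|x|\leq r$. Assume that $\delta:=\norm{e}_0\leq\lambda^{-8}$. Then there are real $h,F\in C_c^\infty\big((0,T)\times\{|x|<r+3T\}\big)$ with $|h|\leq1/2$ for which the following holds. If
\[
X_hu=F|\xi|^{\nu-1},\qquad u(0,\cdot)=e,
\]
then $e^+:=u(T,\cdot)$ is supported in $|x|\leq r+5T$, and for all $m\geq1$,
\begin{align}
\norm{h}_{C^m}+\norm{F}_{C^m}&\leq C_m\lambda^{2m+1}\delta^{1/2},\label{step:a}\\
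\norm{e^+}_m&\leq C_m\big(\norm{e}_m+\theta^m\big),\label{step:b}\\
\norm{e^+}_0&\leq C_m\theta^{6p}\Big(\delta^{3/2}+\theta^{-m}\big(1+\norm{e}_m\big)\Big).\label{step:c}
\end{align}
\end{proposition}

\begin{remark}
Although $h$ and $F$ oscillate at frequency $\lambda$, the estimate \eqref{step:b} involves only the much lower frequency $\theta$. This is where invisibility is used to all orders. With $\lambda^m$ in place of $\theta^m$, the iteration in Section \ref{sect:main} would not close.
\end{remark}

If $\delta=0$, we take $h=F=0$. So, assume $\delta>0$, and let
\[
\eta=\lambda^3\delta^{1/2}\leq\lambda^{-1}.
\]

\subsection{Construction of the object and the medium}\label{sect:construction}

Choose cutoffs $\psi,\tilde\psi\in C_c^\infty(\R^n)$ with values in $[0,1]$ such that
\begin{gather*}
\psi=1\text{ on }\{|x|\leq r+T\},\qquad\supp\psi\subset\{|x|<r+2T\},\\
\tilde\psi=1\text{ on }\{|x|\leq r+2T\},\qquad\supp\tilde\psi\subset\{|x|<r+3T\},
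\end{gather*}
and such that their derivatives of order $m$ are bounded by $C_mT^{-m}$. For $0\leq t\leq T$ and $|v|=1$, let
\[
G(t,x,v)=e(x-tv,v).
\]
Then $\psi G=G$. Fix a real Schwartz function $\zeta$ on $\R^n$ whose integral is one and whose higher moments all vanish. Let $S_\theta$ be convolution in $x$ with $\theta^n\zeta(\theta x)$, so that $|G-S_\theta G|\leq C_m\theta^{-m}\norm{e}_m$. Using Proposition \ref{prop:span}, define
\[
b_j(t,x)=\psi(x)\,\beta_j\big(S_\theta G(t,x,\cdot)\big),\qquad W_j(v)=W_{\tau_j}(\omega_j\cdot v).
\]
Because $\partial_tG=-v\cdot\nabla_xG$, all derivatives of $S_\theta G$ in $(t,x)$ can be put on the kernel of $S_\theta$. Together with \eqref{span}, this gives
\begin{equation}\label{bj}
|\partial_{t,x}^\alpha b_j|\leq C_\alpha\theta^{K+|\alpha|}\delta,\qquad\Big|G-\sum_jb_jW_j\Big|\leq C_m\theta^{K-m}\norm{e}_m .
\end{equation}

To keep different phases from interacting, we use them at different times. Fix nonnegative $\chi,\tilde\chi\in C_c^\infty((0,1))$ with $\int\chi=1$ and $\tilde\chi=1$ near $\supp\chi$. Define the $1$-periodic functions
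\[
\chi_j(y)=J\sum_{i\in\mathbb Z}\chi\big(J(y-i)-j+1\big),\qquad\tilde\chi_j(y)=\sum_{i\in\mathbb Z}\tilde\chi\big(J(y-i)-j+1\big).
\]
Each $\chi_j$ has mean one. The functions $\chi_j(\theta^2t)$ and $\tilde\chi_j(\theta^2t)$ are supported in the open set
\[
I_j=\Big\{t:\ \theta^2t\in\Big(\frac{j-1}J,\frac jJ\Big)+\mathbb Z\Big\},
\]
and the sets $I_j$ are disjoint. For $t\in I_j$, let $\tau=\tau_j$ and $\omega=\omega_j$, and let $\vp$ be given by \eqref{phase}. We now define
\begin{align}
F&=a\cos\vp,&a&=\delta^{1/2}\,\tilde\chi(t/T)\,\tilde\psi(x)\sum_j\tilde\chi_j(\theta^2t),\label{def:F}\\
h&=b\cos\vp,&b&=-2\,\delta^{-1/2}\,T^{-1}\chi(t/T)\sum_j\chi_j(\theta^2t)\,b_j(t,x).\label{def:h}
\end{align}
These functions are smooth. They vanish for $t$ outside the compact set
\[
P=\supp\Big(\tilde\chi(t/T)\sum_j\tilde\chi_j(\theta^2t)\Big)\subset(0,T)\cap\bigcup_jI_j .
\]
Note that $a=\delta^{1/2}$ in a neighborhood of $\supp b$. Since $\theta^2J\leq\Theta$, we obtain from \eqref{bj}
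\begin{equation}\label{ab}
|\partial_t^i\partial_x^\alpha a|\leq C_{i,\alpha}\,\delta^{1/2}\Theta^i\theta^{|\alpha|},\qquad|\partial_t^i\partial_x^\alpha b|\leq C_{i,\alpha}\,\lambda\delta^{1/2}\Theta^i\theta^{|\alpha|}.
\end{equation}
As $\lambda\tau_j\leq\lambda^2$, this proves \eqref{step:a}. It also gives
\begin{equation}\label{hx}
|\partial_x^\alpha h|\leq C_\alpha\,\eta\,\lambda^{|\alpha|-2}.
\end{equation}
For large $\theta_*$, it follows that $|h|\leq1/2$ and that $|\xi|$ changes by a factor of at most two along each ray. The rays have speed at most two, and this gives the statement about $\supp e^+$.

\subsection{Propagation of the oscillations}

In the next definition, the constants and the number of terms are required to be independent of $\theta$, $e$ and $r$.

\begin{definition}\label{def:class}
We consider smooth functions on $[0,T]\times Z$ that are homogeneous in $\xi$ and compactly supported in $x$. Such a function $a_0$ is an \emph{amplitude of size $M$} if
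\[
|\partial_t^i\partial_z^\alpha a_0|\leq C_{i,\alpha}\,M\,\Theta^i\theta^{|\alpha|}\qquad\text{on }|\xi|=1,\text{ for all }i,\alpha .
\]
A function $u$ belongs to the class $\cS(M)$ if, for every $N$, it can be written as a finite sum
\begin{equation}\label{expansion}
u=a_0+\sum_{k\neq0}a_ke^{\mi k\vp}+\rho_N,\qquad\sup_t\norm{\rho_N(t)}_N\leq C_NM\theta^{-N}.
\end{equation}
Here the $a_k$ are amplitudes of size $M$, which may depend on $N$, and for $k\neq0$ they vanish when $t\notin P$.
\end{definition}

The oscillating terms vanish at $t=T$. Therefore, $u\in\cS(M)$ implies
\begin{equation}\label{class-bounds}
\sup_t\norm{u(t)}_m\leq C_mM\lambda^m,\qquad\norm{u(T)}_m\leq C_mM\theta^m .
\end{equation}
Let $E$ be the solution operator for $X_0$ with zero initial data,
\[
Eu(t,x,\xi)=\int_0^tu\big(t',x-(t-t')v,\xi\big)\,\md t' .
\]

\begin{lemma}\label{lemma:propagation}
Let $M>0$.
\begin{enumerate}
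\item[i)] Let $k\neq0$ be fixed, and let $a_k$ be an amplitude of size $M$ that vanishes for $t\notin P$. For every $N$, there is an $N'$, depending only on $N$ and $p$, such that
\begin{equation}\label{parametrix}
E\big(a_ke^{\mi k\vp}\big)=e^{\mi k\vp}\sum_{i=0}^{N'-1}\frac{(-X_0)^ia_k}{\big(\mi k\lambda(\tau-\omega\cdot v)\big)^{i+1}}+\rho_N,
\end{equation}
where $\rho_N$ satisfies the bound in \eqref{expansion}. The sum is an amplitude of size $M$ that vanishes for $t\notin P$.
\item[ii)] If $u\in\cS(M)$, then $Eu\in\cS(M)$ and $B_hu\in\cS(\eta M)$.
\item[iii)] If $u\in\cS(M)$, then the solution of $X_hw=u$, $w(0)=0$, satisfies
\[
\norm{w(T)}_m\leq C_mM\theta^m,\qquad\norm{(w-Eu+EB_hEu)(T)}_0\leq C\eta^2M .
\]
\end{enumerate}
\end{lemma}

We prove this lemma in Appendix \ref{proof:propagation}.

\subsection{Proof of Proposition \ref{prop:step}}

It remains to show \eqref{step:b} and \eqref{step:c}. Let $\Psi(z)$ be the point at time $0$ of the ray that is at $z$ at time $T$. For $h=0$, this map is $\Psi_0(x,\xi)=(x-Tv,\xi)$. We have
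\begin{equation}\label{split}
e^+=e\circ\Psi+w(T),\qquad\text{where }\ X_hw=u_0:=F|\xi|^{\nu-1},\quad w(0)=0 .
\end{equation}

\emph{The rays.} Let $y_0$ be a component of $(x-tv,\xi)$, and let $y$ solve $X_hy=0$, $y(0)=y_0(0)$. Then $y(T)$ and $y_0(T)$ are the corresponding components of $\Psi$ and $\Psi_0$. Furthermore, $X_h(y-y_0)=-B_hy_0$, and this is in $\cS(\eta)$ by \eqref{ab}. Lemma \ref{lemma:propagation} iii) gives
\begin{equation}\label{Psi}
\norm{\Psi-\Psi_0}_m\leq C_m\eta\,\theta^m .
\end{equation}
In particular, for $j\geq1$ the derivatives of $\Psi$ of order $j$ are bounded by $C_j\theta^{j-1}$ on $|\xi|=1$. By the chain rule and \eqref{interp},
\[
\norm{e\circ\Psi}_m\leq C_m\sum_{j\leq m}\theta^{m-j}\norm{e}_j\leq C_m\big(\theta^m\delta+\norm{e}_m\big).
\]
Since $u_0\in\cS(\delta^{1/2})$, the lemma also gives $\norm{w(T)}_m\leq C_m\theta^m$. This proves \eqref{step:b}.

For large $\theta_*$ and $|\xi|=1$, the segment from $\Psi_0(z)$ to $\Psi(z)$ lies in the region $1/2\leq|\xi|\leq2$, by \eqref{Psi}. Hence,
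\begin{equation}\label{err1}
\norm{e\circ\Psi-e\circ\Psi_0}_0\leq C\eta\norm{e}_1\leq C_m\eta\big(\theta\delta+\theta^{1-m}\norm{e}_m\big).
\end{equation}

\emph{The interaction.} The function $u_0$ contains only the terms $k=\pm1$. By \eqref{parametrix}, $Eu_0(T)=O(\theta^{-N})$ for every $N$. Near $\supp b$, the amplitude $a$ is the constant $\delta^{1/2}$, so only the term $i=0$ of \eqref{parametrix} is present there. Thus, near $\supp b$, the function $Eu_0$ equals the function $U$ in \eqref{def:U}, up to a remainder that is $O(\theta^{-N})$ in $\norm{\cdot}_N$.

Now we apply \eqref{mean}. The amplitudes $a_{\pm2}$ have size $\eta\delta^{1/2}$ and vanish for $t\notin P$. By Lemma \ref{lemma:propagation} i), they contribute only $O(\theta^{-N})$ at time $T$. Using \eqref{def:h} and Lemma \ref{lemma:propagation} iii), we obtain, on $|\xi|=1$,
\begin{equation}\label{wT}
w(T,x,v)=-\sum_jW_j(v)\int_0^T\frac{\chi(t/T)}T\,\chi_j(\theta^2t)\,b_j\big(t,x-(T-t)v\big)\,\md t+O\big(\eta^2\delta^{1/2}+\theta^{-N}\big).
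\end{equation}

\emph{The switching.} The periodic function $\chi_j-1$ has mean zero and has $L^1$ norm at most two on a period. Its successive periodic primitives of mean zero are therefore bounded by two. We integrate by parts $m$ times in \eqref{wT}. Each integration gains a factor $\theta^{-2}$ and, by \eqref{bj}, loses a factor $\theta$. Since $J\leq\theta^K$ and $|W_j|\leq C\theta^2$, we may replace every $\chi_j$ by $1$ with a total error of at most $C_m\theta^{2K+2-m}$.

After this replacement, \eqref{bj} allows us to replace $\sum_jb_jW_j$ by $G$, with an error of at most $C_m\theta^{K-m}\norm{e}_m$. Finally,
\[
G\big(t,x-(T-t)v,v\big)=e(x-Tv,v)
\]
does not depend on $t$, and $T^{-1}\chi(t/T)$ has integral one. We conclude that
\begin{equation}\label{err2}
\norm{w(T)+e\circ\Psi_0}_0\leq C\eta^2\delta^{1/2}+C_m\theta^{2K+2-m}\big(1+\norm{e}_m\big).
\end{equation}
Because $\eta=\theta^{3p}\delta^{1/2}$, the estimate \eqref{step:c} follows from \eqref{split}, \eqref{err1} and \eqref{err2}.\qed

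\section{The range and the kernel of the light ray transform}\label{sect:main}

\subsection{Arbitrary data}

Our first main theorem shows that every data set is produced by some object in some nearly homogeneous medium.

\begin{theorem}\label{thm:range}
Let $n\geq2$ and $\nu\geq0$. Let $e\in C^\infty(Z)$ be real, homogeneous of degree $\nu-1$, and supported in $|x|\leq R$. Let $0<\epsilon\leq1/2$, and let $m_0\geq1$ be an integer. Then there are real $h,f_0\in C^\infty(\R^{1+n})$, supported in $[0,\epsilon]\times\{|x|\leq R+\epsilon\}$, such that
\[
\norm{h}_{C^{m_0}}\leq\epsilon\qquad\text{and}\qquad\cL_{1+h}\big(f_0\,\md t^\nu\big)=e .
\]
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:step} in consecutive slabs whose lengths have a finite sum. In this proof, $C_m$ denotes the constant in that proposition. Choose integers
\[
A\geq\max\{24p+4,\ 2p(2m_0+1)+2\},\qquad M=15A .
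\]
Let $\theta_0\geq\max\{\theta_*,3C_M,2\}$, and set
\[
\theta_{q+1}=\theta_q^{5/4},\qquad T_q=\theta_q^{-1/2},\qquad t_q=\sum_{i<q}T_i,\qquad t_\infty=\sum_{i\geq0}T_i .
\]
We take $\theta_0$ so large that $5t_\infty\leq\epsilon$ and $C_{m_0}\sum_q\theta_q^{-1}\leq\epsilon$.

\emph{The iteration.} We construct functions $e_q$, supported in $|x|\leq R+5t_q$, such that
\begin{equation}\label{induction}
\delta_q:=\norm{e_q}_0\leq\theta_q^{-A},\qquad\norm{e_q}_M\leq\theta_q^{9M/10}.
\end{equation}
Let $e_0=-\epsilon_0e$, where $\epsilon_0>0$ is so small that \eqref{induction} holds for $q=0$. Assume \eqref{induction} holds for some $q$. Since $A\geq8p$, Proposition \ref{prop:step} applies to $e_q$ with $\theta=\theta_q$. It provides $h_q$, $F_q$ and $e_{q+1}:=e_q^+$. By \eqref{step:b} and \eqref{step:c},
\begin{gather*}
\norm{e_{q+1}}_M\leq2C_M\theta_q^M\leq\theta_q^{9M/8}=\theta_{q+1}^{9M/10},\\
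\delta_{q+1}\leq C_M\theta_q^{6p}\big(\theta_q^{-3A/2}+2\theta_q^{-M/10}\big)=3C_M\theta_q^{6p-3A/2}\leq\theta_q^{-5A/4}=\theta_{q+1}^{-A}.
\end{gather*}
In the last inequality, we used $A/4\geq6p+1$. This proves \eqref{induction} for all $q$.

\emph{Smoothness.} In this paragraph, the implied constants may depend on $e$ and $\theta_0$, but not on $q$. Fix $m\geq1$ and let $y_q=\theta_q^{-9m/10}\norm{e_q}_m$. By \eqref{step:b},
\[
y_{q+1}\leq C_m\theta_q^{-m/8}(y_q+1).
\]
The factor in front tends to zero, so $(y_q)$ is bounded. Now assume that $\delta_q=O(\theta_q^{-B})$ for some $B\geq A$. Then \eqref{step:c} with $m\geq15B$ gives
\[
\delta_{q+1}=O\big(\theta_q^{6p-3B/2}\big)=O\big(\theta_{q+1}^{-B'}\big),\qquad B'=B+\frac{B-24p}5\geq B+\frac45 .
\]
Repeating this argument, we see that $\delta_q=O(\theta_q^{-B})$ for every $B$. By \eqref{step:a}, the series
\[
h(t,x)=\sum_qh_q(t-t_q,x),\qquad F(t,x)=\sum_qF_q(t-t_q,x)
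\]
converge in every $C^m$. Their sums are smooth and are supported in $[0,t_\infty]\times\{|x|\leq R+\epsilon\}$. Furthermore, \eqref{step:a}, \eqref{induction} and the choice of $A$ give $\norm{h_q}_{C^{m_0}}\leq C_{m_0}\theta_q^{-1}$. Hence, $\norm{h}_{C^{m_0}}\leq\epsilon$.

\emph{The data.} Let $u$ be the smooth solution of $X_hu=F|\xi|^{\nu-1}$ with $u(0,\cdot)=e_0$. On $[t_q,t_{q+1}]$, only $h_q$ and $F_q$ are present, so $u(t_q,\cdot)=e_q$ for all $q$. Since $\delta_q\to0$, continuity gives $u(t_\infty,\cdot)=0$. By Lemma \ref{lemma:transport}, the function $f_0=\epsilon_0^{-1}(1+h)^{1-\nu}F$ has the required property.
\end{proof}

\subsection{Invisible objects}

We can now answer the question of injectivity.

\begin{theorem}\label{thm:kernel}
Let $n\geq2$, and let $\Omega\subset\R^{1+n}$ be a nonempty open set. Let $0<\epsilon\leq1/2$, and let $m_0\geq1$ be an integer. Then there is a wave speed $c$ with
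\[
c-1\in C_c^\infty(\Omega),\qquad\norm{c-1}_{C^{m_0}}\leq\epsilon,
\]
for which the following holds.
\begin{enumerate}
\item[i)] The functions $f\in C_c^\infty(\Omega)$ whose integrals over all null geodesics of $g_c$ vanish form an infinite dimensional space.
\item[ii)] For every $\nu\geq1$, the kernel of $\cL_c$ on smooth symmetric $\nu$-tensors with compact support in $\Omega$ is infinite dimensional modulo the natural kernel.
\end{enumerate}
\end{theorem}

\begin{proof}
First, we construct one invisible object of order $\nu\geq0$ in the box
\[
Q=[-2\varrho,\varrho]\times\{|x|\leq3\varrho\},\qquad0<\varrho<1/2 .
\]
Let $f_-\geq0$ be smooth, positive at $(-\varrho,0)$, and supported in the ball of radius $\varrho/4$ about this point. Define
\[
e(x,\xi)=-|\xi|^{\nu-1}\int_\R f_-(t,x+tv)\,\md t .
\]
This function is smooth and is supported in $|x|\leq2\varrho$. Theorem \ref{thm:range} gives $h$ and $f_0$, supported in $Q\cap\{t\geq0\}$, with $\cL_{1+h}(f_0\,\md t^\nu)=e$. Here $h$ can be made arbitrarily small in any given $C^m$ norm. For $t\leq0$, the rays are those of Minkowski space, so $\cL_{1+h}(f_-\,\md t^\nu)=-e$. Therefore,
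\[
f=(f_-+f_0)\,\md t^\nu\qquad\text{satisfies}\qquad\cL_{1+h}f=0 .
\]

The integral of $f$ over the part $t\leq0$ of $\gamma_z$ is $-e(z)$. Fix $v_0\in S^{n-1}$ and let $x_0=\varrho v_0$. Then $e(x_0,v_0)\neq0$, whereas $e(x_0,v)=0$ for $v$ near $-v_0$. Thus, $e(x_0,\cdot)$ is not real analytic on $S^{n-1}$. On the other hand, for an element $\md^s\mathfrak a+g_c\odot\mathfrak b$ of the natural kernel, the integral up to a given point is $\mathfrak a(\dot\gamma,\dots,\dot\gamma)$, evaluated at that point. On $|\xi|=1$, this is a polynomial in $v$, and it is zero if $\nu=0$. So, $f$ is not in the natural kernel.

Now choose translated boxes $Q_1,Q_2,\dots$ of this type in a fixed compact subset of $\Omega$, with pairwise disjoint time intervals. Choose a sequence $(\nu_i)$ in which every nonnegative integer occurs infinitely often. In $Q_i$, construct $h^{(i)}$ and a tensor $f^{(i)}$ of order $\nu_i$ as above, with $\|h^{(i)}\|_{C^{m_0+i}}\leq2^{-i}\epsilon$. Then $c=1+\sum_ih^{(i)}$ is smooth and satisfies the stated bounds.

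During the time interval of $Q_i$, the null geodesics for $c$ are null geodesics for $1+h^{(i)}$. Hence, $\cL_cf^{(i)}=0$ for all $i$. Consider a nontrivial finite linear combination of the $f^{(i)}$ of one order, and take the earliest box that has a nonzero coefficient. In this box, the argument of the previous paragraph shows that the combination is not in the natural kernel. This proves i) and ii).
\end{proof}

\begin{remark}
The failure of injectivity is not caused by a degeneracy of the rays. Our metrics are globally hyperbolic, and every light ray escapes to spatial infinity when $\epsilon$ is small and $\Omega$ is bounded. If, in addition, $m_0\geq2$, there are no conjugate points in any prescribed bounded region, and the timelike cylinders $\{|x|=\mathrm{const}\}$ remain strictly convex with respect to the light rays. Thus, analyticity of the metric cannot be weakened to smoothness in the support theorems of \cite{St17}.
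\end{remark}

\section{Conclusion and Outlook}

In Minkowski space, invisible directions make the light ray transform unstable, but they do not destroy uniqueness. We have shown that an arbitrarily small smooth motion of the medium can turn this instability into exact non-uniqueness, for functions and for tensors of all orders. Consequently, any uniqueness theorem for this transform must restrict the metric by more than smoothness and closeness to the Minkowski metric, or it must restrict the class of objects, as in \cite{VW}.

Our wave speeds are specially constructed, and we make no claim about generic metrics. We also used that the medium is homogeneous before each correction step. It would be interesting to know whether non-injective metrics accumulate at every smooth Lorentzian metric. Finally, the case $\nu=2$ concerns the linearization of scattering rigidity for light rays. Whether our invisible tensors lead to different media with exactly the same scattering relation is a separate question, which we have not settled.

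\appendix
\section{Appendix}

\subsection{The weights: proof of Proposition \ref{prop:span}}\label{proof:span}

We use standard facts about spherical harmonics, see \cite{AH}. In this proof, $C^{-1}$ denotes a positive constant. Let $\alpha=(n-3)/2>-1$. Let $P_l$ be the orthogonal polynomial of degree $l$ for the weight $(1-s^2)^\alpha$ on $[-1,1]$, normalized by $P_l(1)=1$, so that $|P_l|\leq1$. By the Funk--Hecke formula, every spherical harmonic $Y_l$ of degree $l$ satisfies
\begin{equation}\label{FH}
\int_{S^{n-1}}W_\tau(\omega\cdot v)Y_l(\omega)\,\md\omega=|S^{n-2}|\,\mu_l(\tau)\,Y_l(v),\qquad\mu_l(\tau)=\int_{-1}^1W_\tau(s)P_l(s)(1-s^2)^\alpha\,\md s .
\end{equation}

\emph{The multipliers.} We claim that there is a $K'=K'(n,\nu)$ such that, for large $\theta$ and each integer $0\leq l\leq\theta$,
\begin{equation}\label{claim}
|\mu_l(\tau^{(l)})|\geq\theta^{-K'}\qquad\text{for some }\ \tau^{(l)}\in[1+\theta^{-2},\theta^{K'}].
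\end{equation}
For $l=0$, we take $\tau^{(0)}=2$. Indeed, $\mu_0(2)>0$ because $W_2(s)+W_2(-s)>0$ for $|s|<1$.

Let $l\geq1$. Differentiation shows that
\[
W_\tau(s)=(\tau^2-1)^{-\nu/2}\,\frac{\partial}{\partial\tau}\left[\frac{(\tau^2-1)^{1+\nu/2}}{\tau-s}\right]-1-\nu .
\]
Since $P_l$ is orthogonal to the constants, we obtain
\begin{equation}\label{mu-kappa}
\mu_l=(\tau^2-1)^{-\nu/2}\kappa_l',\qquad\kappa_l=(\tau^2-1)^{1+\nu/2}Q_l,\qquad Q_l(\tau)=\int_{-1}^1\frac{P_l(s)(1-s^2)^\alpha}{\tau-s}\,\md s .
\end{equation}
Rodrigues' formula states that
\[
P_l(s)(1-s^2)^\alpha=\frac{(-1)^l\,\Gamma(\alpha+1)}{2^l\,\Gamma(l+\alpha+1)}\,\frac{\md^l}{\md s^l}(1-s^2)^{l+\alpha}.
\]
We integrate by parts $l$ times. The boundary terms vanish because $\alpha>-1$, and so
\begin{equation}\label{Ql}
Q_l(\tau)=\frac{\Gamma(\alpha+1)\,l!}{\Gamma(l+\alpha+1)}\int_{-1}^1\left(\frac{1-s^2}{2(\tau-s)}\right)^l\frac{(1-s^2)^\alpha}{\tau-s}\,\md s>0 .
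\end{equation}
Thus, $\kappa_l>0$. By dominated convergence in \eqref{mu-kappa}, $(\tau-1)Q_l(\tau)\to0$ as $\tau\downarrow1$, and hence $\kappa_l(\tau)\to0$. So, $\kappa_l$ is not constant. For the finitely many $l\leq\nu+1$, we can therefore choose a fixed $\tau^{(l)}>1$ with $\mu_l(\tau^{(l)})\neq0$.

Now let $\nu+2\leq l\leq\theta$, and let $\tau_-=1+\theta^{-2}$. We restrict the integral \eqref{Ql} to the interval $1/\theta\leq1-s\leq2/\theta$. There,
\[
\frac{1-s^2}{2(\tau_--s)}=\frac{1+s}2\cdot\frac{1-s}{1-s+\theta^{-2}}\geq\frac{1-1/\theta}{1+1/\theta},
\]
so the $l$-th power of this quantity is at least $C^{-1}$. The factor $(1-s^2)^\alpha/(\tau_--s)$ and the factor in front of the integral are each at least $C^{-1}\theta^{-|\alpha|}$. Since $2|\alpha|+1\leq n$, it follows that
\[
Q_l(\tau_-)\geq C^{-1}\theta^{-n},\qquad\kappa_l(\tau_-)\geq C^{-1}\theta^{-n-\nu-2}.
\]
On the other hand, $P_l$ is orthogonal to the polynomials of degree less than $\nu+2$. So, we may replace $(\tau-s)^{-1}$ by $(s/\tau)^{\nu+2}(\tau-s)^{-1}$ in the definition of $Q_l$. This gives $\kappa_l(\tau)\leq C/\tau$ for $\tau\geq2$, uniformly in $l$. For $\tau_+=\theta^{n+\nu+3}$ and large $\theta$, we therefore have $\kappa_l(\tau_+)\leq\kappa_l(\tau_-)/2$. By the mean value theorem, there is a $\tau^{(l)}\in[\tau_-,\tau_+]$ with
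\[
|\mu_l(\tau^{(l)})|\geq\tau_+^{-\nu}\,\frac{\kappa_l(\tau_-)}{2\tau_+}.
\]
This proves \eqref{claim}.

\emph{Discretization.} By Carath\'eodory's theorem on convex hulls, there is a cubature formula on $S^{n-1}$ that is exact for all polynomials of degree at most $2\theta^3$ and has positive weights $w_i$ and at most $(2\theta^3+1)^n$ nodes $\omega^{(i)}$. The sum of the weights is $|S^{n-1}|$.

Let $Y_l$ be the component of degree $l$ of $Y$. We have the standard bounds
\begin{equation}\label{harmonics}
\sup|Y_l|\leq C\theta^n\sup|Y|\quad(l\leq\theta),\qquad\sup\Big|Y-\sum_{l\leq\theta}Y_l\Big|\leq C_m\theta^{n-m}\norm{Y}_{C^m}.
\end{equation}
Let $j$ run through the pairs $(l,i)$ with $0\leq l\leq\theta$, and define
\[
\tau_j=\tau^{(l)},\qquad\omega_j=\omega^{(i)},\qquad\beta_j(Y)=\frac{w_i\,Y_l(\omega^{(i)})}{|S^{n-2}|\,\mu_l(\tau^{(l)})}.
\]
By \eqref{claim} and \eqref{harmonics}, the number of pairs, the $\tau_j$ and the norms of the $\beta_j$ are bounded by a fixed power of $\theta$.

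For $\tau\geq1+\theta^{-2}$, we expand
\[
W_\tau(s)=(1-s^2)\sum_{k\geq0}\frac{(k+1)s^k}{\tau^{k+2}}+\nu\sum_{k\geq0}\frac{s^{k+1}}{\tau^{k+1}}.
\]
The terms with $k\leq\theta^3$ form a polynomial of degree at most $\theta^3+2$. The remaining terms sum to at most $C\theta^5e^{-\theta/2}$ on $[-1,1]$, because $(1+\theta^{-2})^{-\theta^3}\leq e^{-\theta/2}$. The cubature formula is exact for this polynomial, evaluated at $\omega\cdot v$, times $Y_l(\omega)$. Hence, \eqref{FH} gives
\[
\Big|Y_l(v)-\sum_i\beta_{(l,i)}(Y)\,W_{\tau^{(l)}}(\omega^{(i)}\cdot v)\Big|\leq C\theta^{K'+n+5}e^{-\theta/2}\sup|Y| .
\]
Summing over $l\leq\theta$ and using \eqref{harmonics}, we obtain \eqref{span} for a suitable $K$.\qed

\subsection{Propagation: proof of Lemma \ref{lemma:propagation}}\label{proof:propagation}

\emph{Part i).} On each set $I_j$, let $y=\tau-\omega\cdot v$, so that $y\geq\theta^{-2}$. On $|\xi|=1$, we have
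\[
|\nabla_\xi y|=\sqrt{1-(\omega\cdot v)^2}\leq\sqrt{2y}\leq\sqrt2\,\theta y,
\]
and $|\partial_\xi^\alpha y|\leq C_\alpha\leq C_\alpha\theta^{|\alpha|}y$ for $|\alpha|\geq2$. By the chain rule,
\[
|\partial_\xi^\alpha(1/y)|\leq C_\alpha\theta^{2+|\alpha|}.
\]
Also, $y$ is independent of $x$ and locally constant in $t$ near $P$. Thus, division by $\lambda y$ multiplies the size of an amplitude supported in $t\in P$ by $\theta^2/\lambda$. The operator $X_0$ multiplies the size by $\Theta$. By \eqref{parameters},
\[
\Theta\,\theta^2/\lambda\leq\theta^{-1}.
\]
So, the sum in \eqref{parametrix} is an amplitude of size $M$, and it vanishes for $t\notin P$.

Let $V$ be this sum times $e^{\mi k\vp}$. Since $X_0\vp=\lambda y$, the terms of $X_0V$ telescope, and
\[
X_0V=a_ke^{\mi k\vp}-\frac{(-X_0)^{N'}a_k}{(\mi k\lambda y)^{N'}}\,e^{\mi k\vp}.
\]
The last amplitude has size $M\theta^{-N'}$. Therefore, the last term is bounded by $CM\lambda^N\theta^{-N'}$ in $\norm{\cdot}_N$. We have $V(0)=0$, and $E$ is bounded in the norm $\sup_t\norm{\cdot}_N$. Taking $N'=(p+1)N+1$ proves i).

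\emph{Part ii).} Write $u$ as in \eqref{expansion}. Differentiation under the integral sign shows that $Ea_0$ satisfies the bounds of an amplitude of size $M$ for derivatives in $z$. The bounds for derivatives in $t$ follow by induction from $\partial_tEa_0=a_0-v\cdot\nabla_xEa_0$ and $\theta\leq\Theta$. Part i) applies to the oscillating terms, and $E\rho_N$ is again a remainder. Hence, $Eu\in\cS(M)$.

By \eqref{ab}, both $h$ and $\nabla_xh$ are sums of terms with the factors $e^{\pm\mi\vp}$. Their amplitudes vanish for $t\notin P$ and have sizes $\lambda\delta^{1/2}$ and $\lambda^2\delta^{1/2}$, respectively. Applied to $a_ke^{\mi k\vp}$, the operators $\nabla_x$ and $\nabla_\xi$ multiply the size of the amplitude by at most $\lambda$. So, $B_h(a_ke^{\mi k\vp})$ is a sum of terms with the factors $e^{\mi(k\pm1)\vp}$, whose amplitudes have size $\eta M$ and vanish for $t\notin P$. For the remainder, \eqref{hx} gives
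\[
\norm{B_h\rho_{N''}(t)}_N\leq C_N\,\eta\,\lambda^N\norm{\rho_{N''}(t)}_{N+1}.
\]
Using the expansion of $u$ of order $N''=(p+1)N+1$, we conclude that $B_hu\in\cS(\eta M)$.

\emph{Part iii).} We begin with a crude estimate. Let $|w|_m=\max_{j\leq m}\lambda^{-j}\norm{w}_j$. By \eqref{hx}, for $j\geq1$ the derivatives of order $j$ in $z$ of the coefficients of $X_h$ are bounded by $C_j\lambda^{j-1}$ on $|\xi|=1$. Hence, for $|\alpha|\leq m$, the commutator $[\partial_z^\alpha,X_h]w$ is bounded there by $C_m\lambda^{|\alpha|}|w|_m$. We integrate $X_h\partial_z^\alpha w$ along a ray that ends on $|\xi|=1$. On such a ray, $1/2\leq|\xi|\leq2$. Gronwall's inequality gives
\begin{equation}\label{crude}
\sup_t|w(t)|_m\leq C_m\sup_t|X_hw(t)|_m\qquad\text{if }w(0)=0,
\end{equation}
for smooth homogeneous $w$ with compact support in $x$.

Now let $w$ be as in iii), and define $w_0=Eu$ and $w_{i+1}=-EB_hw_i$. By ii), $w_i\in\cS(\eta^iM)$, and
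\[
X_h\Big(w-\sum_{i<N}w_i\Big)=-B_hw_{N-1}\in\cS(\eta^NM).
\]
From \eqref{crude} and the first bound in \eqref{class-bounds}, we obtain
\[
\Big\|\Big(w-\sum_{i<N}w_i\Big)(T)\Big\|_m\leq C_{m,N}\,\lambda^m\eta^NM .
\]
The case $m=0$, $N=2$ is the second estimate in iii). For the first estimate, take $N=m+1$. Since $\eta\lambda\leq1$, the right-hand side is at most $C_mM$. The second bound in \eqref{class-bounds} gives $\norm{w_i(T)}_m\leq C_mM\theta^m$ for $i<N$, and the proof is complete.\qed

\end{document}
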